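\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}

\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\pr}{\mathop{\mathrm{pr}}}
\newcommand{\T}{{\rm T}}

\title{Induced Gaussian replication in logistic regression\\ with many covariates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The paper shows that logistic regression with a fixed design can be converted by randomisation into a normal-theory linear model with known covariance, and back again, at the cost of an arbitrarily small fraction of the Fisher information. The error is measured in total variation for the whole coefficient vector. It is smaller than any power of the sample size $n$ when the linear predictors are bounded and the largest leverage is $o(1/\log^2 n)$. For balanced designs this allows $d=o(n/\log^2n)$ covariates, whereas existing comparisons with Gaussian experiments require $d^2=o(n)$. One consequence is finite-sample control of the false discovery rate, with no model for the covariates and no sparsity. The leverage condition cannot be relaxed by more than a factor $\log n$. The construction pairs binary outcomes with synthetic normal variables and resamples each pair given its sufficient statistic.

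\bigskip

\noindent \emph{Some key words:} asymptotic equivalence; co-sufficiency; deficiency; false discovery rate; induced replication; logistic regression.
\end{abstract}

\section{Introduction}\label{secIntro}

Much of the practice of logistic regression rests on treating the model as a normal-theory linear model whose precision matrix is the Fisher information. \citet{LeCam} gave such substitutions an exact meaning. One experiment can stand in for another if the observations of the second can be manufactured from those of the first, to within a small error in total variation, without knowledge of the parameter. Every procedure for the second experiment then carries over, together with its error rates. The theme of the present work is that this remains possible when the number of covariates is within logarithmic factors of the sample size, provided that a small fraction of the information is given up.

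Let $Y_1,\ldots,Y_n$ be independent binary outcomes with
\begin{equation}\label{eqModel}
\pr(Y_i=1)=\Lambda(x_i^\T\theta),\qquad \Lambda(t)=e^t/(1+e^t).
\end{equation}
The $x_i^\T$ are the rows of a fixed $n\times d$ matrix $X$ of rank $d$. The Fisher information and the largest leverage are
\[
\II(\theta)=\sum_{i=1}^n\Lambda'(x_i^\T\theta)x_ix_i^\T,\qquad h=\max_i x_i^\T(X^\T X)^{-1}x_i .
\]
Always $h\geq d/n$, and we call a design balanced if $h=O(d/n)$.

The comparisons with Gaussian experiments known to us stop at $d\asymp n^{1/2}$. \citet{Carter} bounded the deficiency for $d$ multinomial cells by a multiple of $d n^{-1/2}\log d$. \citet{GramaNussbaum} treated nonparametric generalised linear models of smoothness above $1/2$, for which the effective dimension is $o(n^{1/2})$, and \citet{BrownZhang} showed that asymptotic equivalence of standard nonparametric experiments fails at smoothness $1/2$. The Bernstein--von Mises theorem of \citet{Katsevich} for logistic regression requires $d^2=o(n)$. Higher dimensions have been reached for particular statistics: for a scalar functional by bias correction \citep{KoltchinskiiLi,Lin}, and for maximum likelihood with Gaussian covariates \citep{SurCandes}. Recent finite-sample work concerns the likelihood-ratio statistic \citep{Chardon,Naumov}. These results do not transfer arbitrary procedures from one model to the other.

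The limitation matters for variable selection. The knockoff filter of \citet{BarberCandes} controls the false discovery rate in finite samples for a fixed design, but needs a normal linear model. Methods for binary outcomes assume a distribution for the covariates \citep{Candes}, or give asymptotic guarantees for random designs \citep{MaCaiLi,Dai}.

Two questions therefore appear to be open. Can model \eqref{eqModel} be replaced by a Gaussian experiment of essentially the same information when $d$ far exceeds $n^{1/2}$? Can the finite-sample guarantees of the linear model be had for it? Propositions \ref{propLocal} and \ref{propGlobal} and Corollary \ref{corFDR} answer both affirmatively when $h\log^2n\to0$.

The starting point is the principle of \citet{BatteyReid}, developed there for model assessment. Rather than estimating unknown parameters, they use the sufficiency structure of the model, with external randomisation if necessary, to induce replicates of known distribution. We use three of their ingredients: conditioning within matched pairs, the separation of a normal linear model into sufficient and co-sufficient parts, and synthetic replicates of a normal observation. Here the pairs are artificial and the conditioning is repeated many times, in an arrangement that forgets its starting values while wasting almost no information.

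\section{Comparison of experiments by induced replication}\label{secCompare}

\subsection{Deficiency and Gaussian replicates}

For experiments $\mathcal E=(P_\theta)$ and $\mathcal F=(Q_\theta)$ on the same parameter set, the deficiency is
\[
\delta(\mathcal E,\mathcal F)=\inf_{T}\sup_\theta\sup_S|(TP_\theta)(S)-Q_\theta(S)|,
\]
where $T$ ranges over Markov kernels and $S$ over events. Composing a procedure for $\mathcal F$ with a kernel $T$ changes its risk, for any loss in $[0,1]$, by at most the error of $T$.

\begin{definition}[\textbf{Conditionally Gaussian experiment}]\label{defGauss}
An experiment is \emph{conditionally Gaussian} if it yields a pair $(J,Z)$, with $J$ a positive definite matrix, such that $Z$ given $J$ is $N(\theta,J^{-1})$.
\end{definition}

The $d$ coordinates of $J^{1/2}(Z-\theta)$ are then independent and standard normal at the true $\theta$. In the terminology of \citet{BatteyReid}, they are interest-dependent replicates, and our aim is to induce them through randomisation. Conditioning on the sufficient statistic $X^\T Y$ is of no help, since for generic covariates it determines $Y$ \citep{BarberJanson}. The following two examples supply a conditioning argument that does not degenerate.

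\subsection{Two exact examples}

\begin{example}[A binary outcome matched to a normal one]\label{exPair}
Let $U\sim N(\eta,\sigma^2)$ and $Y\sim{\rm Bernoulli}\{\Lambda(\eta)\}$ be independent, with $\sigma$ known. Their joint density is proportional to $\exp\{\eta(u/\sigma^2+y)-u^2/(2\sigma^2)\}$, so $S=U+\sigma^2Y$ is sufficient for $\eta$, and
\[
\frac{\pr(Y=1\mid S)}{\pr(Y=0\mid S)}=\exp\Bigl\{\frac{S^2-(S-\sigma^2)^2}{2\sigma^2}\Bigr\}=\exp(S-\sigma^2/2).
\]
Draw $Y'$ from this conditional distribution and put $U'=S-\sigma^2Y'$. Then $(U',Y')$ has the same distribution as $(U,Y)$, whatever the value of $\eta$.

The sufficient statistic is that of \citet{StefanskiCarroll} for logistic regression with measurement error. Markov chains that are driven by binary responses and have a known invariant distribution have been used to track abilities in psychometrics \citep{BrinkhuisMaris,Bolsinova}. \hfill$\square$
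\end{example}

\begin{example}[Exchange with a block of outcomes]\label{exBlock}
Let $A$ be a set of rows, with design $X_A$ and outcomes $Y_A$. Let $G\sim N(\theta,wI)$ be independent of $Y_A$, and suppose that $wX_A^\T X_A\preceq\sigma^2I$. Draw $V\sim N(0,\sigma^2I-wX_AX_A^\T)$ independently. Then $U=X_AG+V$ is $N(X_A\theta,\sigma^2I)$, so every outcome in $A$ has its own independent normal partner.

Apply Example \ref{exPair} to each pair. That is, draw conditionally independent variables $Y_i'$ and update $G$ by
\begin{equation}\label{eqExchange}
\begin{split}
Y_i'&\sim{\rm Bernoulli}\bigl[\Lambda\{x_i^\T G+V_i+\sigma^2(Y_i-\tfrac12)\}\bigr],\quad i\in A,\\
G'&=G+wX_A^\T(Y_A-Y_A').
\end{split}
\end{equation}
The normal vector $R=G-w\sigma^{-2}X_A^\T U$ is uncorrelated with $U$, and hence independent of $(U,Y_A,U',Y_A')$. Since $G'=R+w\sigma^{-2}X_A^\T U'$, the pair $(G',Y_A')$ has the same distribution as $(G,Y_A)$. In particular, $G'$ is exactly normal and independent of $Y'_A$. \hfill$\square$
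\end{example}

Example \ref{exBlock} preserves a Gaussian replicate but does not create one. If $G$ starts at a wrong value, however, the exchange passes part of the error to $Y_A'$. The next section exploits this.

\section{An array of exchanges}\label{secArray}

\subsection{Construction}\label{secConstruction}

Fix a centre $\theta_0$ and a constant $\kappa>0$ with
\begin{equation}\label{eqKappa}
\II(\theta_0)\succeq\kappa X^\T X ,
\end{equation}
and write $\Theta(\theta_0,r)=\{\theta:\max_i|x_i^\T(\theta-\theta_0)|\leq r\}$ and $c_i=\Lambda'(x_i^\T\theta_0)\leq1/4$. Choose coordinates in which $\II(\theta_0)=I$. Then $X^\T X\preceq I/\kappa$ and $|x_i|^2\leq h/\kappa$, where $|\cdot|$ is the Euclidean norm. Given $r>0$ and $0<\sigma\leq1/10$, put
\begin{equation}\label{eqConstants}
\omega=\sigma e^{-4r-1},\quad N=\lfloor\omega h^{-1/2}\rfloor,\quad a=\kappa\sigma^2/4,\quad v=aN,\quad\lambda=\sigma a .
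\end{equation}
Partition the rows into blocks $A_1,\ldots,A_N$ such that, for every $l$,
\begin{equation}\label{eqBlocks}
\frac{1-\sigma}{N}I\preceq\sum_{i\in A_l}c_ix_ix_i^\T\preceq\frac{1+\sigma}{N}I,\qquad X_{A_l}^\T X_{A_l}\preceq\frac{2}{\kappa N}I .
\end{equation}
Appendix \ref{appBlocks} shows that a random partition has these properties with high probability. Let $\Pi$ be Euclidean projection onto the polytope $\mathcal P=\Theta(\theta_0,2r)$.

\begin{definition}[\textbf{Exchange array}]\label{defArray}
The state is $(g_1,\ldots,g_K,y)\in\mathcal P^K\times\{0,1\}^n$. \emph{Step $(k,l)$} applies \eqref{eqExchange} to $g_k$ and $y_{A_l}$, with $w=v+(l-1)\lambda$. It then adds independent $N(0,\lambda I)$ noise to $g_k$ and applies $\Pi$. The \emph{array} performs steps $(1,1),\ldots,(1,N)$, then $(2,1),\ldots,(2,N)$, and so on up to $(K,N)$, each with fresh randomness.
\end{definition}

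Since $v\leq w\leq(1+\sigma)v$, \eqref{eqBlocks} gives $wX_{A_l}^\T X_{A_l}\preceq\sigma^2I$, as Example \ref{exBlock} requires. No step involves the unknown $\theta$. The added noise smooths the discrete jumps in \eqref{eqExchange}, and in total it inflates the variance of each $g_k$ only by the factor $1+\sigma$.

\subsection{An informal calculation}

The array resembles a cross-flow heat exchanger. Each $g_k$ represents precision $1/v$ and each block carries information about $1/N$, their ratio being $a$. A step moves a fraction of about $a$ of the error in $g_k$ into the block, and returns the error that the block has already acquired. One wrongly initialised $g_k$ therefore spoils about $1/a$ blocks, and $K$ of them spoil about $(K/v)N$.

If the total Gaussian precision $K/v$ is below one, the last blocks stay clean and every $g_k$ emerges almost exactly $N\{\theta,(1+\sigma)vI\}$. If $K/v$ exceeds one, the roles reverse: genuine Gaussian replicates turn wrongly initialised outcomes into a sample from \eqref{eqModel}. Reusing the resampled outcomes is what avoids a loss of information. Appendices \ref{appStep} and \ref{appLocal} replace this calculation by a proof, which tracks Lipschitz constants one coordinate block at a time in the manner of \citet{Dobrushin}.

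\section{Gaussian replicates in logistic regression}\label{secMain}

\subsection{Local comparison}

Let $\mathcal B$ denote model \eqref{eqModel}, and let $\mathcal G_\tau$ be the experiment that observes $Z\sim N[\theta,\{\tau\II(\theta_0)\}^{-1}]$.

\begin{proposition}\label{propLocal}
Suppose that \eqref{eqKappa} holds, and give both experiments the parameter set $\Theta(\theta_0,r)$.
\begin{enumerate}
\item[(a)] For every $\tau\in(0,1)$ there is an $r>0$, and for every $r>0$ there is a $\tau>0$, such that
\[
\delta(\mathcal B,\mathcal G_\tau)\leq Cn^2\exp(-ch^{-1/2}).
\]
\item[(b)] For every $\tau>1$ there is an $r>0$ such that
\[
\delta(\mathcal G_\tau,\mathcal B)\leq Cn^2\exp(-ch^{-1/2}).
\]
\end{enumerate}
The choice of $r$ or $\tau$ depends only on the other. The positive constants $c$ and $C$ depend only on $\tau$, $r$ and $\kappa$.
\end{proposition}

The radius $r$ does not shrink with $n$. The kernels are explicit and take $O(1/h)$ steps, each consisting of random draws, matrix operations and one projection onto a polytope.

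\begin{remark}
There is no conflict with the negative result of \citet{BrownZhang}, because $\mathcal G_{1-\varepsilon}$ and $\mathcal G_{1+\varepsilon}$ are not equivalent when $d$ is large. Trading extra noise for accuracy in total variation is familiar from reductions between statistical problems \citep{Brennan,Lou}, which typically act on one observation at a time and inflate the variance by a logarithmic factor. Here the factor is arbitrarily close to one.
\end{remark}

\subsection{Global comparison}

A centre can be estimated from a small part of the sample, which removes the localisation.

\begin{proposition}\label{propGlobal}
Fix $B>0$ and $\varepsilon\in(0,1)$, and take the parameter set $\Theta(0,B)$. There are positive constants $c$ and $C$, depending only on $B$ and $\varepsilon$, such that the following hold for every design, with $\Delta_n=Cn^2\exp(-ch^{-1/2})$.
\begin{enumerate}
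\item[(a)] There is a conditionally Gaussian experiment $\mathcal G$ with
\[
(1-\varepsilon)\II(\theta)\preceq J\preceq\II(\theta)\quad\text{almost surely, for every }\theta,
\]
and a kernel from $\mathcal B$ to $\mathcal G$ with error at most $\Delta_n$.
\item[(b)] Every conditionally Gaussian experiment $\mathcal G$ in which $J\succeq(1+\varepsilon)\II(\theta)$ almost surely, for every $\theta$, satisfies $\delta(\mathcal G,\mathcal B)\leq\Delta_n$.
\end{enumerate}
\end{proposition}

If $h\log^2n\to0$, then for each fixed $\varepsilon$ the bound $\Delta_n$ is eventually below $n^{-1/\varepsilon}$. We may therefore let $\varepsilon$ tend to zero slowly, with $\Delta_n$ still smaller than every power of $n$.

\subsection{Finite-sample inference}

\citet[Theorem 2]{BarberCandes} proved that the knockoff+ filter at level $q$ has false discovery rate at most $q$ in a homoscedastic normal linear model whose design has full column rank and at least twice as many rows as columns.

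\begin{corollary}\label{corFDR}
Let $(J,Z)$ be the output of the kernel in Proposition \ref{propGlobal}(a), and let $W\sim N(0,I_d)$ be independent of it. Apply the knockoff+ filter at level $q$ to the design and response
\[
\begin{pmatrix}J^{1/2}\\0\end{pmatrix}\in\RR^{2d\times d},\qquad \begin{pmatrix}J^{1/2}Z\\W\end{pmatrix}\in\RR^{2d}.
\]
For every $\theta\in\Theta(0,B)$, the false discovery rate for the hypotheses $\theta_j=0$ is at most $q+\Delta_n$.
\end{corollary}

\begin{proof}
In the experiment $\mathcal G$, conditionally on $J$, this is a normal linear model with coefficient $\theta$ and unit variance. The false discovery proportion lies in $[0,1]$, so passing from $\mathcal G$ to the output of the kernel changes its expectation by at most $\Delta_n$.
\end{proof}

The filter is thus run on a linear model that has at least a fraction $1-\varepsilon$ of the information in every direction. The same argument applies to any procedure that is exact for normal data with known covariance, including simultaneous confidence regions and post-selection inference by randomisation \citep{RasinesYoung}. Conversely, Proposition \ref{propLocal}(b) shows that, on $\Theta(\theta_0,r)$, no procedure for the binary outcomes can improve appreciably on what is attainable in $\mathcal G_{1+\varepsilon}$.

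\subsection{A limit on the leverage}

A standard moment-matching argument, as used for instance by \citet{CaiLow}, shows that a logarithmic condition on $h$ is needed.

\begin{proposition}\label{propLower}
Consider the one-way layout with $d$ groups of size $m$, so that $h=1/m=d/n$, and take $B=1$ and $\varepsilon$ fixed. If $n\to\infty$ with $h\geq7/\log n$, then every conditionally Gaussian experiment with $J\succeq(1-\varepsilon)\II(\theta)$ has $\delta(\mathcal B,\mathcal G)\geq1/2-o(1)$.
\end{proposition}

\section{Discussion and open problems}

The barrier at $d\asymp n^{1/2}$ disappears once equivalence is required only up to a vanishing fraction of the information. For balanced designs with bounded linear predictors, logistic regression then lies between two Gaussian experiments of almost the same precision for all $d=o(n/\log^2n)$. Normality comes from the exact invariance in Example \ref{exBlock}, rather than from a central limit theorem, which is why the error is so small.

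The results leave a gap of one factor $\log n$ between Propositions \ref{propGlobal} and \ref{propLower}. In the proof, one logarithm pays for the number of blocks and the other for smoothing at each step, and we do not know whether the second is necessary. The global result assumes bounded linear predictors, although the local one needs only \eqref{eqKappa}.

The constants obtained here are poor, and we make no claim about performance at moderate sample sizes. The output also depends on the auxiliary randomisation. Example \ref{exPair} has a counterpart in any natural exponential family, so extensions to Poisson and multinomial regression seem plausible, but we have not proved them.

\appendix

\section{Blocks and invariance}\label{appBlocks}

We use the following case of the matrix Chernoff inequality \citep[Theorem 1.1]{Tropp}. Suppose that $\sum_iu_iu_i^\T=I_d$ and $|u_i|^2\leq R$, and retain each index independently with probability $p$. For $0<t\leq1$, the sum of the retained $u_iu_i^\T$ lies between $(1-t)pI$ and $(1+t)pI$, except with probability at most
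\begin{equation}\label{eqChernoff}
2d\exp\{-t^2p/(3R)\}.
\end{equation}

Assign rows to blocks independently and uniformly. Apply \eqref{eqChernoff} with $p=1/N$, first to $u_i=c_i^{1/2}x_i$ with $t=\sigma$, and then to $u_i=(X^\T X)^{-1/2}x_i$ with $t=1$. Since $\kappa\leq1/4$, \eqref{eqBlocks} fails with probability at most $4Nd\exp\{-\kappa\sigma^2/(Nh)\}$. As $N\leq h^{-1/2}\leq n^{1/2}$, this is at most $4n^2\exp(-\kappa\sigma^2h^{-1/2})$.

The bounds of Proposition \ref{propLocal} are trivial when they exceed one. By enlarging $C$ and reducing $c$, we may therefore assume that $N$ exceeds any fixed constant and that a partition satisfying \eqref{eqBlocks} exists. We fix the first such partition in some enumeration.

\begin{lemma}\label{lemInvariance}
Let $\theta\in\Theta(\theta_0,r)$. Start the array at $(\Pi G_1,\ldots,\Pi G_K,Y)$, where $G_k\sim N(\theta,vI)$ and $Y$ follows \eqref{eqModel}, all independently. The final state is then within total variation distance
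\begin{equation}\label{eqInvariance}
2nK(N+1)\exp\{-\kappa r^2/(4vh)\}
\end{equation}
of $K$ independent $N\{\theta,(1+\sigma)vI\}$ vectors together with an independent sample from \eqref{eqModel}.
\end{lemma}

\begin{proof}
Run the array without projections. By Example \ref{exBlock}, its components remain independent, $y$ keeps its distribution, and $g_k\sim N\{\theta,(v+l\lambda)I\}$ after step $(k,l)$. Also $N\lambda=\sigma v$.

Couple this run to the projected one. They agree unless one of $K(N+1)$ normal vectors falls outside $\mathcal P$. That requires $|x_i^\T(g_k-\theta)|>r$ for some $i$, and this variable has variance at most $2vh/\kappa$. A union bound gives \eqref{eqInvariance}.
\end{proof}

Below, $K=O(N)$ and $v\leq h^{-1/2}$, so \eqref{eqInvariance} is at most $Cn^2\exp(-ch^{-1/2})$.

\section{The effect of one step}\label{appStep}

For a function $f$ of the state, let $L_k(f)$ be its Lipschitz constant in $g_k\in\mathcal P$, uniformly over the other arguments. Let $D_if$ be its value with $y_i=1$ minus its value with $y_i=0$. Put
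\[
\|b\|_l^2=\sum_{i\in A_l}c_ib_i^2,\qquad \gamma=v/N^{1/2},\qquad M_l(f)=\gamma^{-1}\sup\|Df\|_l,
\]
the supremum being over all states. Write $P_{kl}f$ for the expected value of $f$ after step $(k,l)$, as a function of the state before it, and set $\rho=2r+6\sigma$.

\begin{lemma}\label{lemStep}
For $k'\neq k$ and $l'\neq l$, the operator $P_{kl}$ does not increase $L_{k'}$ or $M_{l'}$. Moreover,
\begin{align}
L_k(P_{kl}f)&\leq(1-ae^{-\rho})L_k(f)+ae^{\rho}M_l(f),\label{eqL}\\
M_l(P_{kl}f)&\leq e^{\rho}L_k(f)+\sigma M_l(f).\label{eqM}
\end{align}
\end{lemma}

\begin{proof}
The step neither uses nor changes the other arguments, so the first claim follows from Jensen's inequality. Suppress those arguments and the subscripts $k$ and $l$, and write $L=L(f)$ and $M=M(f)$. With $W\sim N(0,I)$, define
\[
F(z,y)=\EE f\{\Pi(z+\lambda^{1/2}W),y\},\qquad z\in\RR^d .
\]
Then
\begin{equation}\label{eqP}
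Pf(g,y)=\EE F(z,Y'),\qquad z=g+wX_A^\T(y-Y'),
\end{equation}
where, given $V$, the $Y'_i$ are independent with success probabilities $p_i=\Lambda\{x_i^\T g+V_i+\sigma^2(y_i-\frac12)\}$. By \eqref{eqBlocks},
\begin{equation}\label{eqNorm}
\|wX_Au\|\leq\gamma e^{2\sigma}|u|,\qquad u\in\RR^d .
\end{equation}

\smallskip
\noindent\emph{Displacements.} Fix $z$, $y$ and numbers $t_i\in[-2,2]$. Replacing $z$ by $z+t_iwx_i$ in the integral defining $F$ amounts to multiplying the integrand by
\[
\ell_i=\exp\{t_iw\lambda^{-1/2}x_i^\T W-t_i^2w^2|x_i|^2/(2\lambda)\}.
\]
By \eqref{eqConstants}, $t_i^2w^2|x_i|^2/\lambda\leq(1+\sigma)^2\sigma N^2h\leq\omega^2/2$. Hence $\EE\ell_i=1$ and $\EE(\ell_i-1)^2\leq\omega^2$.

The map $\Pi$ is $1$-Lipschitz, so $f\{\Pi(\cdot),y\}$ has a gradient $\phi$ almost everywhere, with $|\phi|\leq L$. Evaluating $\phi$ and $D_if$ at $z+\lambda^{1/2}W$, the latter after projection, we have
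\begin{align*}
S_i&:=wx_i^\T\{\nabla F(z+t_iwx_i,y)-\nabla F(z,y)\}=\EE\{wx_i^\T\phi\,(\ell_i-1)\},\\
T_i&:=D_iF(z+t_iwx_i,y)=\EE(\ell_i D_if).
\end{align*}
Apply the Cauchy--Schwarz inequality for each $i$ and sum with weights $c_i$. With \eqref{eqNorm}, this gives
\[
\|S\|\leq\omega\gamma e^{2\sigma}L,\qquad\|T\|\leq(1+\omega^2)^{1/2}\gamma M\leq\gamma e^\sigma M .
\]
Now let $t_i\in[-1,2]$. Integration along a segment gives
\begin{equation}\label{eqSegment}
F(z+t_iwx_i,y)-F\{z+(t_i-1)wx_i,y\}=wx_i^\T\nabla F(z,y)+\bar S_i,
\end{equation}
where $\bar S$ is an average of vectors of the form $S$ and obeys the same bound. Let $y^{i,1}$ and $y^{i,0}$ denote $y$ with $y_i$ set to one and to zero, and put
\[
\Gamma_i=F\{z+(t_i-1)wx_i,y^{i,1}\}-F(z+t_iwx_i,y^{i,0}).
\]
This is minus the left side of \eqref{eqSegment}, plus $D_iF$ at one of the two end points, according to the value of $y_i$. Therefore
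\begin{equation}\label{eqEdge}
\Gamma_i=-wx_i^\T\nabla F(z,y)+R_i,\qquad\|R\|\leq\gamma(\omega e^{2\sigma}L+e^\sigma M).
\end{equation}

\smallskip
\noindent\emph{Proof of \eqref{eqL}.} Let $g\in\mathcal P$ and $|u|=1$. Put
\[
Q_i=\Lambda'\{x_i^\T g+V_i+\sigma^2(y_i-\tfrac12)\},\qquad H=w\sum_{i\in A}Q_ix_ix_i^\T .
\]
Differentiate \eqref{eqP}. The derivative with respect to $p_i$ is the expectation of $\Gamma_i$, evaluated at $(z,Y')$ with $t_i=Y_i'$. So, by \eqref{eqEdge},
\begin{equation}\label{eqGradient}
u^\T\nabla Pf=\EE\Bigl\{(u-Hu)^\T\nabla F(z,Y')+\sum_{i\in A}Q_i(x_i^\T u)R_i\Bigr\}.
\end{equation}
Since $|(\log\Lambda')'|\leq1$, we have $|\log(Q_i/c_i)|\leq2r+\sigma^2/2+|V_i|$. The variable $V_i$ is centred normal with variance at most $\sigma^2$, so $\EE|V_i|\leq\sigma$ and $\EE e^{2|V_i|}\leq e^{2\sigma+2\sigma^2}$. Consequently
\[
\EE Q_i\geq c_ie^{-2r-2\sigma},\qquad \EE Q_i^2\leq c_i^2e^{4r+4\sigma}.
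\]
Also $0\preceq H\preceq\sigma^2I/4$, so $|u-Hu|^2\leq1-(2-\sigma^2/4)u^\T Hu$. Using $(1-x)^{1/2}\leq1-x/2$ and \eqref{eqBlocks},
\[
\EE|u-Hu|\leq1-(1-\sigma^2/8)(1-\sigma)ae^{-2r-2\sigma}\leq1-ae^{-2r-4\sigma}.
\]
The sum in \eqref{eqGradient} is at most $\{\sum_iQ_i^2(x_i^\T u)^2/c_i\}^{1/2}\|R\|$, and the first factor has expectation at most $e^{2r+3\sigma}N^{-1/2}$. As $\gamma N^{-1/2}=a$ and $|\nabla F|\leq L$,
\[
u^\T\nabla Pf\leq(1-ae^{-2r-4\sigma}+a\omega e^{2r+5\sigma})L+ae^{2r+4\sigma}M .
\]
Finally, $\omega e^{2r+5\sigma}\leq\sigma e^{-2r}$, and $e^{-4\sigma}-\sigma\geq e^{-6\sigma}$ for $\sigma\leq1/10$. Since $\mathcal P$ is convex, \eqref{eqL} follows.

\smallskip
\noindent\emph{Proof of \eqref{eqM}.} Changing $y_j$ from zero to one adds $wx_j$ to $z$ and increases $p_j$ by an amount $q_j\in[0,\sigma^2/4]$, which depends on $g$ and $V_j$. The other $p_i$ are unchanged. Conditional expectations given $V$ are affine in $p_j$. Taking all expectations under the current value of $y$, we therefore have
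\[
D_jPf=\EE\{wx_j^\T\nabla F(z,Y')+\bar S_j+q_j\Gamma_j\}.
\]
Here \eqref{eqSegment} is used at $(z,Y')$ with $t_j=1-y_j$, and $\Gamma_j$ is evaluated at $(z,Y')$ with $t_j=Y_j'+1-2y_j\in[-1,2]$. The expectation is the same for all $j$, so the norm can be taken inside it. By \eqref{eqNorm} and \eqref{eqEdge},
\[
\gamma^{-1}\|DPf\|\leq(1+\sigma^2/4)(1+\omega)e^{2\sigma}L+\sigma^2e^\sigma M/4\leq e^{4\sigma}L+\sigma M,
\]
which implies \eqref{eqM}.
\end{proof}

\section{Proof of Proposition \ref{propLocal}}\label{appLocal}

Let $f_0=P_{11}P_{12}\cdots P_{KN}f$ be the expected value of $f$ at the end of the array, as a function of the initial state. For $\beta>0$, put
\[
\xi=1-a(e^{-\rho}-\beta e^\rho)>0,\qquad\zeta=\sigma+e^\rho/\beta .
\]

\begin{lemma}\label{lemFront}
If $L_k(f)\leq C_0\zeta^{K-k}$ and $M_l(f)\leq C_0\beta\xi^{N-l}$ for all $k$ and $l$, then
\[
L_k(f_0)\leq C_0\xi^N\zeta^{K-k},\qquad M_l(f_0)\leq C_0\beta\xi^{N-l}\zeta^K .
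\]
\end{lemma}

\begin{proof}
Put $m_{kl}=C_0\xi^{N-l}\zeta^{K-k}$, and apply the operators to $f$ in turn, beginning with $P_{KN}$. We claim that $L_k\leq m_{kl}$ and $M_l\leq\beta m_{kl}$ just before $P_{kl}$ is applied. The first bound holds by hypothesis when $l=N$, and the second when $k=K$.

If both hold, Lemma \ref{lemStep} shows that, after $P_{kl}$ is applied,
\[
L_k\leq\xi m_{kl}=m_{k,l-1},\qquad M_l\leq\beta\zeta m_{kl}=\beta m_{k-1,l}.
\]
These constants do not increase before $P_{k,l-1}$ and $P_{k-1,l}$, respectively, are reached. The claim follows by induction, and the final bounds are $m_{k0}$ and $\beta m_{0l}$.
\end{proof}

\begin{proof}[Proof of part (a)]
We need constants for which
\begin{equation}\label{eqConditionA}
0<\tau(1+2\sigma)\log\zeta<e^{-\rho}-\beta e^\rho .
\end{equation}
Given $\tau<1$, choose $\beta<1$ so near one that $\tau\log(1/\beta)<1-\beta$. Then \eqref{eqConditionA} holds for small $r$ and $\sigma$, by continuity. Given $r$ instead, take $\sigma=1/10$, $\beta=e^{-2\rho}/2$ and $\tau$ small. In either case $\xi<1<\zeta$. With $K=\lceil\tau(1+2\sigma)v\rceil$,
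\[
\xi^N\zeta^K\leq\zeta\exp\bigl[-v\{e^{-\rho}-\beta e^\rho-\tau(1+2\sigma)\log\zeta\}\bigr]\leq C\exp(-ch^{-1/2}).
\]

The kernel starts the array at $(\theta_0,\ldots,\theta_0,Y)$. It adds independent $N(0,\lambda I)$ noise to each final $g_k$ and averages the results. It then adds normal noise with covariance $[1/\tau-\{(1+\sigma)v+\lambda\}/K]I$, which is nonnegative because $\lambda\leq\sigma v$. Had the array started as in Lemma \ref{lemInvariance}, the output would be within \eqref{eqInvariance} of $N(\theta,I/\tau)$.

To compare the two starts, let $f$ be the probability that the output lies in a given Borel set, as a function of the final state. Then $M_l(f)=0$. Also $L_k(f)\leq\lambda^{-1/2}$, since $N(g,\lambda I)$ and $N(g',\lambda I)$ are within $\lambda^{-1/2}|g-g'|$ in total variation. Lemma \ref{lemFront} gives $L_k(f_0)\leq\lambda^{-1/2}\xi^N\zeta^K$. For $g\in\mathcal P$,
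\[
|g-\theta_0|^2=\sum_ic_i\{x_i^\T(g-\theta_0)\}^2\leq nr^2 .
\]
The two starts therefore give probabilities that differ by at most $Krn^{1/2}\lambda^{-1/2}\xi^N\zeta^K$. Since $K\leq Cn^{1/2}$, the result follows.
\end{proof}

\begin{proof}[Proof of part (b)]
Given $\tau>1$, choose $\beta>1$ so near one that $\beta-1<\tau\log\beta$. For small $r$ and $\sigma$ we then have $\zeta<1<\xi$ and
\[
\beta e^\rho-e^{-\rho}<\tau\log(1/\zeta).
\]
With $K=\lfloor\tau v\rfloor$, it follows as before that $\xi^N\zeta^K\leq C\exp(-ch^{-1/2})$.

Add noise to the observation to obtain $\bar Z\sim N(\theta,vI/K)$. Draw independent $W_1,\ldots,W_K\sim N(0,vI)$, with mean $\bar W$. The vectors $G_k=\bar Z+W_k-\bar W$ are independent $N(\theta,vI)$. The kernel starts the array at $(\Pi G_1,\ldots,\Pi G_K,Y^0)$, where $Y^0$ is drawn independently from \eqref{eqModel} at $\theta_0$, and it returns the final $y$. Had $Y^0$ been drawn at $\theta$, Lemma \ref{lemInvariance} would give the result.

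Let $f$ be the indicator of a set of values of $y$. Then $L_k(f)=0$ and $M_l(f)\leq n^{1/2}/a$, so Lemma \ref{lemFront} gives
\[
\sup\|Df_0\|_l\leq\beta(Nn)^{1/2}\xi^N\zeta^K .
\]
Move the success probabilities of $Y^0$ linearly from their values at $\theta_0$ to those at $\theta$. The increments $b_i$ satisfy $|b_i|\leq re^rc_i$. Along this path the derivative of $\EE f_0$ is $\sum_ib_i\EE D_if_0$. By the Cauchy--Schwarz inequality within each block, its modulus is at most
\[
N\,re^rn^{1/2}\,\beta(Nn)^{1/2}\xi^N\zeta^K\leq Cn^2\exp(-ch^{-1/2}).\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{propGlobal}}

Put $\kappa=\Lambda'(B+1)$, so that $\II(\theta)\succeq\kappa X^\T X$ on $\Theta(0,B+1)$. If $\tilde\theta\in\Theta(\theta,r)$, the bound $|(\log\Lambda')'|\leq1$ gives
\begin{equation}\label{eqInfo}
e^{-r}\II(\theta)\preceq\II(\tilde\theta)\preceq e^r\II(\theta),
\end{equation}
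and the same holds for any subset of the rows.

\begin{proof}[Proof of part (a)]
Let $\tau=1-\varepsilon/2$. Choose $r\leq1$ and $p\leq1/4$ so small that Proposition \ref{propLocal}(a) applies to $(\tau,r)$ and
\[
\tau e^r\leq1,\qquad\tau e^{-r}(1-p/\kappa)\geq1-\varepsilon .
\]
By \eqref{eqChernoff}, unless the asserted bound is trivial, the rows can be split into designs $X_0$ and $X_1$ with
\[
(p/2)X^\T X\preceq X_0^\T X_0\preceq(3p/2)X^\T X .
\]
Their largest leverages are at most $2h/p$ and $2h$. The information $\II_1$ in the second part satisfies $\II_1(\theta)\succeq(1-p/\kappa)\II(\theta)$.

Apply Proposition \ref{propLocal}(a) to the first part, with centre $0$ and radius $B$. This gives $\tilde\theta$ whose distribution is within $Cn^2\exp(-ch^{-1/2})$ of $N\{\theta,4(\tau_0X_0^\T X_0)^{-1}\}$, for some $\tau_0=\tau_0(B)>0$. Under that normal distribution, $x_i^\T\tilde\theta$ has variance at most $8h/(\tau_0p)$ for every $i\leq n$. The event $E=\{\tilde\theta\in\Theta(\theta,r)\}$ therefore fails with probability at most $Cn^2\exp(-ch^{-1/2})$.

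If $\tilde\theta\notin\Theta(0,B+1)$, return anything. Otherwise apply Proposition \ref{propLocal}(a) to the second part with centre $\tilde\theta$, and return its output $Z$ together with $J=\tau\II_1(\tilde\theta)$. The second part is independent of $\tilde\theta$. Hence, on $E$, the conditional distribution of $Z$ given $\tilde\theta$ is within $Cn^2\exp(-ch^{-1/2})$ of $N(\theta,J^{-1})$. On the same event, \eqref{eqInfo} gives $(1-\varepsilon)\II(\theta)\preceq J\preceq\II(\theta)$.

It remains to define $\mathcal G$. Let its precision matrix be this $J$ on $E$ and $\II(\theta)$ otherwise, and let $Z$ be exactly $N(\theta,J^{-1})$ given $J$. Adding the errors above proves the claim.
\end{proof}

\begin{proof}[Proof of part (b)]
Let $\tau=1+\varepsilon/2$. Choose $r\leq1$ and $p>0$ so small that Proposition \ref{propLocal}(b) applies and $(1-p)(1+\varepsilon)e^{-r}\geq\tau$. Following \citet{RasinesYoung}, draw $W\sim N(0,J^{-1})$ and put
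\[
Z_0=Z+\{(1-p)/p\}^{1/2}W,\qquad Z_1=Z-\{p/(1-p)\}^{1/2}W .
\]
Given $J$, these are independent and normal with mean $\theta$ and precisions $pJ$ and $(1-p)J$. Each $x_i^\T Z_0$ has conditional variance at most $h/(p\kappa)$. Thus $Z_0\in\Theta(\theta,r)$, except with probability $2n\exp\{-p\kappa r^2/(2h)\}$.

On that event, \eqref{eqInfo} gives $(1-p)J\succeq\tau\II(Z_0)$. Add noise to $Z_1$ to reduce its precision to $\tau\II(Z_0)$, and apply Proposition \ref{propLocal}(b) with centre $Z_0$. When this is not possible, return anything.
\end{proof}

\section{Proof of Proposition \ref{propLower}}

The coordinates $\theta_j\in[-1,1]$ are the log odds in the $d$ groups. Let $s$ be the odd member of $\{m+1,m+2\}$, and let $p_k=1/2+k/(5s)$ for $k=0,\ldots,s$. These points lie in $[0.5,0.7]$, so their log odds lie in $[0,1]$. Define two priors for a success probability by placing mass $2^{1-s}\binom sk$ at $p_k$, for odd and for even $k$ respectively.

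For a smooth function $\varphi$, the difference between the two expectations is a multiple of an $s$th finite difference. It equals $2^{1-s}(5s)^{-s}\varphi^{(s)}(p^*)$ for some $p^*\in[0.5,0.7]$. This vanishes for polynomials of degree at most $m$. If the groups are drawn independently from either prior, $Y$ therefore has the same marginal distribution under both.

For $\varphi(p)=\log\{p/(1-p)\}$ and $s$ odd,
\[
\varphi^{(s)}(p)=(s-1)!\{p^{-s}+(1-p)^{-s}\}\geq(s-1)!\,2^s .
\]
The prior means of $\psi=d^{-1}\sum_j\theta_j$ thus differ by at least $(2/s)(5e)^{-s}\geq20^{-s}$. As $m\leq(\log n)/7$, this is at least $n^{-3/7}/400$, which is of larger order than $d^{-1/2}$.

Under each prior, $\psi$ is within $O_p(d^{-1/2})$ of its mean. In $\mathcal G$ we have $J\succeq(1-\varepsilon)\Lambda'(1)mI$, so the average of the coordinates of $Z$ is within $O_p(n^{-1/2})$ of $\psi$. The two marginal distributions in $\mathcal G$ are consequently at total variation distance $1-o(1)$. Any kernel from $\mathcal B$ produces the same distribution under both priors, so its error is at least $1/2-o(1)$. \hfill$\square$

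\end{document}
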